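\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\GL{\mathrm{GL}}
\def\U{\mathrm{U}}
\def\A{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\WW{\mathbb{W}}
\def\h{\mathfrak{h}}
\def\Sw{\mathcal{S}}
\def\LL{\mathcal{L}}
\def\OO{\mathcal{O}}

\begin{document}

\title[Howe duality and the trace formula for Lie algebras]
{Howe duality and the spectral side of the\\ trace formula for unitary Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F27, Secondary 11F67, 11F72, 22E50}

\begin{abstract}
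We use Howe duality for equal rank unitary dual pairs to give an automorphic spectral expansion of the trace formula for the Lie algebra of a unitary group. The coefficient of $\pi$ is a square root of the central value $L(1/2,\pi)$. The expansion holds for all test functions when the group is anisotropic, and under a cuspidality condition at one place in general. We deduce a formula of Rodriguez Villegas--Zagier type in every rank, a reciprocity law between central values on $\GL_n$ and square roots of central values on $\U_n$, and a density theorem for invariant distributions on $p$-adic unitary Lie algebras.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $F$ be a number field with adele ring $\A$, and let $E$ be a quadratic extension of $F$ with associated character $\eta$. Let $V$ be a Hermitian space over $E$ of dimension $n$, and put $G=\U(V)$ and $[G]=G(F)\backslash G(\A)$. We write $A^*$ for the adjoint of $A\in\End_E(V)$ and set
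\[ \h=\{X\in \End_E(V): X^*=X\}. \]
Fix $\delta\in E^\times$ of trace zero. Multiplication by $\delta$ identifies $\h$ with the Lie algebra of $G$.

\vskip 5pt

For a Schwartz function $\phi\in\Sw(\h(\A))$, consider
\[ J(\phi)=\int_{[G]}\sum_{X\in\h(F)}\phi(g^{-1}Xg)\,dg. \]
When $V$ is anisotropic, this converges and equals
\begin{equation}\label{E:geom}
\sum_{X\in \h(F)/G(F)}\vol([G_X])\int_{G_X(\A)\backslash G(\A)}\phi(g^{-1}Xg)\,dg.
\end{equation}
The trace formula for the Lie algebra \cite{w97,ch} is the identity $J(\phi)=J(\widehat\phi)$. Both of its sides are geometric, and no automorphic representation appears in it. Our aim is to show that $J$ nevertheless has a spectral side.

\vskip 5pt

The group $G\times G$ acts on $\End_E(V)=\h\oplus\delta\h$ by left and right multiplication, and forms a dual pair of type $\U_n\times\U_n$. Its Weil representation $\omega=\otimes_v\omega_v$ may be realized on $\Sw(\h(\A))$. It depends on an additive character $\psi$ and a Hecke character $\chi$ of $E$, as we specify in \S 2. For irreducible admissible representations $\pi$ and $\sigma$ of $G_v=G(F_v)$, write $\sigma=\theta(\pi)$ if $\pi\boxtimes\sigma^\vee$ is a quotient of $\omega_v$. The notation is justified by the Howe duality theorem:

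\begin{theorem}\label{T:howe}
\noindent (i) Each of $\pi$ and $\theta(\pi)$ determines the other.

\noindent (ii) One has $\dim\Hom_{G_v\times G_v}(\omega_v,\pi\boxtimes\sigma^\vee)\leq 1$.
\end{theorem}

This is due to Howe \cite{howe} at the archimedean places, to M\'inguez \cite{mi} at the split places, and to Waldspurger \cite{w90} in odd residual characteristic. At the remaining places, (ii) is due to Li--Sun--Tian \cite{lst}, and (i) is the equal rank theorem of Gan--Takeda \cite[Theorem 1.3]{gt1}; see also \cite{gt2}. We need it at every place.

\vskip 5pt

Let $L(s,\pi)$ be the standard $L$-function of $\pi$ twisted by $\chi^{-1}$, as defined by the doubling method \cite{lr,y}. For unitary $\pi$, the normalized local doubling zeta integral at the central point attaches to $\phi_1,\phi_2\in\omega_v$ an operator $Z^\natural_\pi(\phi_1,\phi_2)$ on $\pi$. We say that $\pi$ is \emph{$\theta$-fixed} if there is a nonzero equivariant map $t_\pi:\omega_v\to\pi\boxtimes\pi^\vee\subset\End(\pi)$ with
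\begin{equation}\label{E:sqrt}
t_\pi(\phi_1)\circ t_\pi(\phi_2)=Z^\natural_\pi(\phi_1,\phi_2).
\end{equation}
For tempered $\pi$ this means exactly that $\theta(\pi)\cong\pi$ (Proposition \ref{P:temp}). By Theorem \ref{T:howe}(ii), the map $t_\pi$ is unique up to sign. We fix the sign and put
\[ J_\pi(\phi)=\tr t_\pi(\phi). \]
We shall see that $J_\pi$ is a nonzero $G_v$-invariant distribution on $\h_v$. It plays the role of the character of $\pi$. Our main result is the following.

\begin{theorem}\label{T:main}
Let $\phi=\otimes_v\phi_v$, and assume one of the following.
\begin{itemize}
\item[(a)] $V$ is anisotropic. In this case, put $\mathcal{A}=L^2([G])$.
\item[(b)] $n\geq 2$, and at a finite place $u$ split in $E$, the vector $\phi_u$ lies in the supercuspidal part of $\omega_u$. In this case, let $\mathcal{A}$ be the part of $L^2_{\rm cusp}([G])$ which is supercuspidal at $u$.
\end{itemize}
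Then $\mathcal{A}$ has an orthogonal decomposition into irreducible summands $\pi$, independent of $\phi$, such that
\[ J(\phi)=\sum_{\pi}\LL(\pi)\prod_v J_{\pi_v}(\phi_v). \]
The sum converges absolutely and runs over the summands all of whose local components are $\theta$-fixed. The numbers $\LL(\pi)$ do not depend on $\phi$, and for the Haar measure fixed in \S 3 they satisfy
\[ \LL(\pi)^2=\frac{L(1/2,\pi)}{\prod_{i=1}^nL(i,\eta^i)}. \]
\end{theorem}

No temperedness assumption is made, and the endoscopic classification is not used.

\vskip 5pt

For definite spaces the formula is quite explicit. Let $v$ be a real place at which $G_v$ is compact, and let $\lambda$ be a partition with at most $n$ parts. With $H_k$ the $k$-th Hermite polynomial, put
\begin{equation}\label{E:hermite}
h_\lambda(X)=c_\lambda\,\frac{\det\big(H_{\lambda_i+n-i}(x_j)\big)}{\prod_{i<j}(x_i-x_j)}\,e^{-(x_1^2+\cdots+x_n^2)/2}.
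\end{equation}
Here the $x_j$ are the eigenvalues of $aX$, where $a>0$ depends only on $\psi_v$ and $\delta$, and $c_\lambda>0$ makes $h_\lambda$ a unit vector of $L^2(\h_v)$. The $\theta$-fixed representations $\pi_\lambda$ of $G_v$ are indexed by the same partitions (Proposition \ref{P:compact}).

\begin{cor}\label{C:definite}
Assume that $G(F\otimes\RR)$ is compact. For $\lambda=(\lambda_v)_{v|\infty}$ and a factorizable $\phi_f\in\Sw(\h(\A_f))$, one has
\[ \int_{[G]}\sum_{X\in\h(F)}h_\lambda(X)\,\phi_f(g_f^{-1}Xg_f)\,dg
=\sum_{\pi_\infty\cong\pi_\lambda}\LL_f(\pi)\prod_{v<\infty}J_{\pi_v}(\phi_v). \]
The sum on the right is finite, and $\LL_f(\pi)^2=L_f(1/2,\pi)/\prod_{i=1}^n L_f(i,\eta^i)$, where $L_f$ denotes the finite part of an $L$-function.
\end{cor}

Thus square roots of central values of $L$-functions of degree $2n$ are computed by rapidly convergent sums over Hermitian matrices.

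\vskip 5pt

The distribution $J$ has a second spectral expansion, over $\GL_n$. Comparing the two gives a reciprocity law between two unrelated families of $L$-functions. Let $\h^\times$ be the set of invertible elements of $\h$, and let $S$ be a sufficiently large finite set of places, containing a finite place $u$ split in $E$.

\begin{theorem}\label{T:recip}
Assume that $V$ is anisotropic and $n\geq2$. Let $\phi_v\in C_c^\infty(\h_v^\times)$ for $v\in S$, with $\phi_u$ a cusp form on $\h_u^\times\cong\GL_n(F_u)$, and let $\phi_v$ be the characteristic function of $\h(\OO_v)$ for $v\notin S$. Then
\begin{multline*}
\sum_{\pi}\LL(\pi)\prod_vJ_{\pi_v}(\phi_v)\\
=c_S\sum_{\tau}\frac{L(1,\tau\times\tau^\vee\otimes\eta)}{\operatorname{Res}_{s=1}L(s,\tau\times\tau^\vee)}
\int_{\RR}L^S(\tfrac12+it,\tau)\prod_{v\in S}I_{\tau_v}(\phi_v|\det|^{it})\,dt.
\end{multline*}
Here $\tau$ runs over the cuspidal representations of $\GL_n(\A)/\RR_{>0}$ which are unramified outside $S$ and supercuspidal at $u$, the terms of $\tau$ and $\tau\otimes\eta$ being taken together. The $I_{\tau_v}$ are the local relative characters \eqref{E:I}, and $c_S\neq0$ is independent of $\phi$.
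\end{theorem}

Finally, the distributions $J_\pi$ are as plentiful as characters are on the group.

\begin{theorem}\label{T:density}
Assume that $V$ is anisotropic, and let $u$ be any finite place. For $\phi_u\in\Sw(\h_u)$, the following are equivalent:
\begin{itemize}
\item[(i)] $J_\pi(\phi_u)=0$ for every $\theta$-fixed unitary representation $\pi$ of $G_u$;
\item[(ii)] every $G_u$-invariant distribution on $\h_u$ vanishes on $\phi_u$.
\end{itemize}
\end{theorem}

Note that every $p$-adic Hermitian space is a localization of an anisotropic global one.

\vskip 5pt

Let us indicate the earlier work closest to ours.

\begin{enumerate}[$\bullet$]
\item For $n=1$, Corollary \ref{C:definite} expresses the square root of a central Hecke $L$-value as a value of a derivative of a unary theta series. This is the formula of Rodriguez Villegas--Zagier \cite{rz}. Yang \cite{yang} derived formulas of this kind from the dual pair $\U_1\times\U_1$, and we follow him in using the Rallis inner product formula. In higher rank, square roots of central values have been obtained from Gan--Gross--Prasad periods, for example by Harris \cite{ha}.

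\item When $E$ is replaced by $F\times F$, the theta kernel becomes the kernel of Godement--Jacquet \cite{gj}. The central value then factors as $L(1/2,\tau)L(1/2,\tau^\vee)$, and its square root is essentially $L(1/2,\tau)$. Theorem \ref{T:main} shows that the square root survives when there is no such factorization.

\item The functions \eqref{E:hermite} are the free fermion states of the matrix harmonic oscillator \cite{bipz}.

\item Theorem \ref{T:recip} belongs to the family of spectral reciprocity laws which goes back to Motohashi \cite{mo}; see \cite{jn} for one on $\GL_n$. Its right side comes from zeta functions of the type introduced by Sato \cite{sato}, which we evaluate using the work of Jacquet \cite{j} and Feigon--Lapid--Offen \cite{flo}.

\item The passage from a trace formula to a density theorem follows Kazhdan \cite{ka}.
\end{enumerate}

\vskip 5pt

The proofs are short because the hard inputs (Howe duality, the Siegel--Weil formula and the factorization of unitary periods) are quoted. The new point is to regard the theta kernel as an operator on a single space of automorphic forms, and to compute its trace. When $V$ is isotropic, our result is incomplete: we do not treat the continuous and residual spectra, and so we do not expand the truncated distribution of \cite{ch} for arbitrary test functions.

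\section{\textbf{Square Roots of the Local Zeta Integral}}

We first specify the Weil representation. Give $\WW=\End_E(V)$ the symplectic form
\[ \langle\!\langle A,A'\rangle\!\rangle=\operatorname{Tr}_{E/F}\big(\tr(A^*A')/2\delta\big). \]
For $X,Y,X',Y'\in\h$ one has
\[ \langle\!\langle X+\delta Y,X'+\delta Y'\rangle\!\rangle=\tr(XY'-YX'), \]
so that $\h$ and $\delta\h$ are Lagrangian. The action $(g,h)A=gAh^{-1}$ preserves the form, and $\WW=V\otimes_EV^\vee$ exhibits $G\times G$ as a unitary dual pair of equal rank.

\vskip 5pt

Fix a nontrivial character $\psi$ of $F\backslash\A$. The Heisenberg group of $\WW$ acts on $\Sw(\h(\A))$ by the Schr\"odinger representation $\rho$, in which $\h$ acts by translations and $\delta\h$ acts by multiplication by characters. Fix a unitary Hecke character $\chi$ of $E$ with $\chi|_{\A^\times}=\eta^n$. By \cite{k94,hks}, it determines a splitting over the first copy of $G$, hence a unitary action $\omega_1$ of $G(\A)$. The functional
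\[ \Theta(\phi)=\sum_{X\in\h(F)}\phi(X) \]
is invariant under $\omega_1(G(F))$.

\vskip 5pt

Let $C$ be complex conjugation of functions. Then $C\rho(A,z)C=\rho(A^*,-z)$. Since $(gA^*)^*=Ag^{-1}$, the operators $C\omega_1(g)C$ give a splitting over the second copy of $G$. The two actions commute, as they do for any dual pair \cite{mvw}. We define
\[ \omega(g,h)=\omega_1(g)\cdot C\omega_1(h)C. \]
Then $\Theta$ is invariant under $G(F)\times G(F)$, and
\begin{equation}\label{E:swap}
\overline{\omega(g,h)\phi}=\omega(h,g)\overline{\phi},\qquad \Theta(\overline\phi)=\overline{\Theta(\phi)}.
\end{equation}
The following proposition links $\omega$ to the Lie algebra. It is clear up to a character of $G$, and the issue is that this character is trivial. We defer the proof to the last section.

\begin{prop}\label{P:diag}
For $g\in G(\A)$ and $\phi\in\Sw(\h(\A))$, one has
\[ \omega(g,g)\phi(X)=\phi(g^{-1}Xg). \]
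\end{prop}

For the rest of this section we fix a place $v$ and drop it from the notation. If $v$ is archimedean, we work with smooth vectors, continuous maps and completed tensor products. Let $\pi$ be an irreducible unitary representation of $G$. We view $\pi\boxtimes\pi^\vee$ as a space of trace class operators, on which $(g,h)$ acts by $B\mapsto\pi(g)B\pi(h)^{-1}$.

\vskip 5pt

Let $\langle\ ,\ \rangle$ be the inner product of $L^2(\h)$ for the self-dual measure. For $\phi_1,\phi_2\in\omega$, consider
\begin{equation}\label{E:zeta}
Z_\pi(\phi_1,\phi_2)=\int_G\langle\phi_1,\omega(g,1)\overline{\phi_2}\rangle\,\pi(g)\,dg.
\end{equation}
The scalar function in the integrand is the restriction to $G$ of a Siegel--Weil section on the doubled group. Extending this section to a standard one gives the doubling zeta integral $Z_\pi(s;\phi_1,\phi_2)$, which formally equals \eqref{E:zeta} at $s=0$. By \cite{y}, its quotient by $L(s+\frac12,\pi)$ is holomorphic. We put
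\[ Z^\natural_\pi(\phi_1,\phi_2)=b\cdot\frac{Z_\pi(s;\phi_1,\phi_2)}{L(s+\frac12,\pi)}\Big|_{s=0},
\qquad b=\prod_{i=1}^nL(i,\eta^i). \]
This is the operator in \eqref{E:sqrt}.

\vskip 5pt

Suppose that all data are unramified and that $\vol(G(\OO))=1$. Let $\phi^0$ be the characteristic function of $\h(\OO)$, and let $e_\pi$ be the projection onto the spherical line. The unramified computation \cite{lr} gives $Z^\natural_\pi(\phi^0,\phi^0)=e_\pi$. If $\pi$ is $\theta$-fixed, then $t_\pi(\phi^0)$ lies in $\CC e_\pi$, and so equals $\pm e_\pi$. We always choose the sign $+$.

\vskip 5pt

By Proposition \ref{P:diag}, the distribution $J_\pi=\tr\circ\, t_\pi$ is invariant. For finitely many distinct $\pi$, the map $\oplus\, t_\pi$ has dense image, because the $\pi\boxtimes\pi^\vee$ are irreducible and pairwise inequivalent. Hence the $J_\pi$ are nonzero and linearly independent.

\begin{prop}\label{P:temp}
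A tempered representation $\pi$ is $\theta$-fixed if and only if $\theta(\pi)\cong\pi$.
\end{prop}

\begin{proof}
The condition is clearly necessary. Conversely, let $t:\omega\to\pi\boxtimes\pi^\vee$ be nonzero and equivariant. Since $\pi$ is tempered, \eqref{E:zeta} converges weakly and is a nonzero multiple of $Z^\natural_\pi$. Consider the Hermitian form
\[ (\phi\otimes\bar x,\ \phi'\otimes\bar x')\longmapsto\langle Z_\pi(\phi,\overline{\phi'})x',x\rangle \]
on $\omega\otimes\bar\pi$. It is positive semidefinite \cite[Theorem A.5]{hls}, and it is nonzero because $\theta(\pi)\neq0$ (see \cite{y} and \cite[\S 11]{gqt}). It factors through the big theta lift of $\pi$, which has finite length. Its nondegenerate quotient is unitary, hence semisimple, hence irreducible by Theorem \ref{T:howe}.

The map $\phi\otimes\bar x\mapsto\overline{t(\phi)^*x}$ realizes the same irreducible quotient. By the uniqueness of invariant inner products, $Z_\pi(\phi,\overline{\phi'})$ is a fixed nonzero multiple of $t(\phi)t(\phi')^*$. Moreover, $\phi\mapsto t(\overline\phi)^*$ is linear and equivariant by \eqref{E:swap}, so it is a multiple of $t$. Thus a suitable multiple of $t$ satisfies \eqref{E:sqrt}.
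\end{proof}

At a split finite place, every tempered $\pi$ satisfies $\theta(\pi)\cong\pi$, by \eqref{E:split} below and \cite{gj}. At a nonsplit finite place, $\theta$ is described by root numbers in \cite{gi}.

\begin{prop}\label{P:compact}
Let $v$ be real, and let $G$ be compact of volume $1$. The $K$-finite part of $\omega$ is $\bigoplus_\lambda\pi_\lambda\boxtimes\pi_\lambda^\vee$, where $\lambda$ runs over the partitions with at most $n$ parts. Each $\pi_\lambda$ is $\theta$-fixed, and
\[ J_{\pi_\lambda}(\phi)=\pm\Big(\frac{b}{L(1/2,\pi_\lambda)}\Big)^{1/2}\int_\h\phi(X)h_\lambda(X)\,dX. \]
\end{prop}

\begin{proof}
After rescaling $X$ by some $a>0$, the vacuum vector is $e^{-\tr X^2/2}$. Let $\Delta$ be the Laplacian of the form $\tr X^2$. The Bargmann transform $P(X)e^{-\tr X^2/2}\mapsto e^{\Delta/4}P$ identifies the $K$-finite vectors with the polynomials on $\h\otimes\CC=M_n(\CC)$. Up to a character, $G\times G$ acts on these by left and right translation.

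By the Cauchy decomposition, there is one irreducible summand for each $\lambda$, and it contains the Schur polynomial $s_\lambda$. By Proposition \ref{P:diag}, $s_\lambda$ is fixed by the diagonal subgroup. The summand therefore has the form $\pi_\lambda\boxtimes\pi_\lambda^\vee$.

On invariant functions, $\Delta$ acts as $D^{-1}(\sum_j\partial_j^2)D$, where $D=\prod_{i<j}(x_i-x_j)$. Since $Ds_\lambda=\det(x_j^{\lambda_i+n-i})$ and $e^{-\partial^2/4}x^k=2^{-k}H_k(x)$, the vector corresponding to $s_\lambda$ is a multiple of $h_\lambda$.

Let $d=\dim\pi_\lambda$, and give $\End(\pi_\lambda)$ the inner product $d\tr(BB'^*)$. Then $d^{-1}\mathrm{Id}$ is a unit vector. Let $t:\omega\to\End(\pi_\lambda)$ be the equivariant map which is isometric on the $\lambda$-th summand and sends $h_\lambda$ to $d^{-1}\mathrm{Id}$. Schur orthogonality gives $Z_{\pi_\lambda}(\phi,\overline{\phi'})=t(\phi)t(\phi')^*$. The maps $t$ and $\phi\mapsto t(\overline\phi)^*$ are proportional and agree on $h_\lambda$, so they are equal. Hence $t(\phi_1)t(\phi_2)=Z_{\pi_\lambda}(\phi_1,\phi_2)$. Finally, $\tr t(\phi)$ is the inner product of $t(\phi)$ with $d^{-1}\mathrm{Id}$, which is $\langle\phi,h_\lambda\rangle$.
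\end{proof}

We shall use the following standard lemma twice.

\begin{lemma}\label{L:cusp}
Let $k$ be a nonarchimedean local field and let $n\geq2$. The supercuspidal parts of $\Sw(M_n(k))$ for the left and the right action of $\GL_n(k)$ coincide. Both equal the space of cusp forms in $C_c^\infty(\GL_n(k))$.
\end{lemma}

\begin{proof}
Filter $\Sw(M_n(k))$ by rank. For either action, the piece of rank $0$ is trivial, and the pieces of rank strictly between $0$ and $n$ are induced from proper parabolic subgroups. These pieces have no supercuspidal part. The remaining piece is the regular representation, for which the assertion is well known.
\end{proof}

\section{\textbf{Proof of Theorem \ref{T:main}}}

In case (a), put $\omega^c=\omega$. In case (b), let $\omega^c$ be the direct summand of $\omega$ which is supercuspidal at $u$. By \eqref{E:split} and Lemma \ref{L:cusp}, it does not matter which copy of $G_u$ is used here. In particular, $\omega^c$ is stable under complex conjugation.

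\vskip 5pt

For $\phi\in\omega^c$, consider the theta kernel
\[ \theta_\phi(g,h)=\Theta(\omega(g,h)\phi). \]
It has uniform moderate growth and is cuspidal in each variable. Hence it is rapidly decreasing on $[G]\times[G]$, together with all its derivatives. The operator
\[ T_\phi f(g)=\int_{[G]}\theta_\phi(g,h)f(h)\,dh \]
is therefore of trace class, and its trace is the integral of the kernel over the diagonal. It vanishes on $\mathcal{A}^\perp$ and takes values in $\mathcal{A}$. Writing $R$ for right translation, we obtain from \eqref{E:swap} and Proposition \ref{P:diag} that
\begin{equation}\label{E:T}
T_{\omega(g,h)\phi}=R(g)T_\phi R(h)^{-1},\qquad T_\phi^*=T_{\overline\phi},\qquad \tr T_\phi=J(\phi).
\end{equation}

\vskip 5pt

For $f$ in an irreducible subspace $\pi\subset\mathcal{A}$, the functions $T_\phi^*f$ are the complex conjugates of the global theta lifts of $f$. Vectors in the complement of $\omega^c$ lift $f$ to zero, so the whole lift of $\pi$ is cuspidal. Thus we may apply the Rallis inner product formula in equal rank. It rests on the Siegel--Weil formula of \cite{i1,i2}; see \cite{y} and \cite{gqt}. In our notation it reads as follows.

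\begin{theorem}\label{T:rallis}
For an irreducible subspace $\pi\subset\mathcal{A}$, the function $L(s,\pi)$ is holomorphic at $s=1/2$. For smooth $f,f'\in\pi$ and factorizable $\phi_1,\phi_2\in\omega^c$,
\[ \big\langle T^*_{\overline{\phi_2}}f,\ T^*_{\phi_1}f'\big\rangle
=\kappa\cdot\frac{L(1/2,\pi)}{\prod_{i=1}^nL(i,\eta^i)}\cdot
\Big\langle\bigotimes_vZ^\natural_{\pi_v}(\phi_{1,v},\phi_{2,v})f,\ f'\Big\rangle, \]
where $\kappa>0$ depends only on $V$ and on the measure $dg=\prod_vdg_v$.
\end{theorem}

Multiplying $dg$ by a constant multiplies $\kappa$ by the same constant. We fix $dg$ so that $\kappa=1$. We choose the local measures so that $G(\OO_v)$ has volume $1$ for almost all $v$, and so that $G_v$ has volume $1$ whenever it is a compact real group. Denote the quotient of $L$-values in the theorem by $\Lambda(\pi)$. By \eqref{E:T}, the left side of the formula equals $\langle T_{\phi_1}T_{\phi_2}f,f'\rangle$.

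\vskip 5pt

Write $\mathcal{A}=\widehat\bigoplus_\pi M_\pi\otimes\pi$, with finite dimensional multiplicity spaces $M_\pi$, and let $P_\pi$ be the projection onto $M_\pi\otimes\pi$. Then
\[ J(\phi)=\sum_\pi\tr(P_\pi T_\phi P_\pi). \]
By \eqref{E:T}, the map $\phi\mapsto P_\pi T_\phi P_\sigma$ is an equivariant map
\[ \omega^c\longrightarrow\Hom(M_\sigma,M_\pi)\otimes(\pi\boxtimes\sigma^\vee). \]
It vanishes unless $\sigma_v\cong\theta(\pi_v)$ for every $v$. Only those $\pi$ with $\theta(\pi_v)\cong\pi_v$ for all $v$ can therefore contribute to the trace.

\vskip 5pt

Fix such a $\pi$. Theorem \ref{T:howe}(i) shows that $P_\pi T_\phi P_\sigma=P_\sigma T_\phi P_\pi=0$ for $\sigma\not\cong\pi$. Thus every $T_\phi$ commutes with $P_\pi$. We distinguish two cases.

\vskip 5pt
\noindent{\bf \underline{Case 1: $T_\phi P_\pi\neq0$ for some $\phi$}.}
\vskip 5pt

By Theorem \ref{T:howe}(ii), the space of equivariant maps $\omega\to\pi\boxtimes\pi^\vee$ is spanned by a pure tensor $t=\otimes_vt_v$, with $t_v(\phi_v^0)=e_{\pi_v}$ for almost all $v$. Hence
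\[ T_\phi|_{M_\pi\otimes\pi}=B\otimes t(\phi) \]
for a nonzero $B\in\End(M_\pi)$ independent of $\phi$. The relation $T_\phi^*=T_{\overline\phi}$ shows that $B^*$ is a multiple of $B$. So $B$ is normal, and in particular $B^2\neq0$.

Apply Theorem \ref{T:rallis} to the subspace $m\otimes\pi$, for each unit vector $m\in M_\pi$. We obtain
\begin{equation}\label{E:key}
\langle B^2m,m\rangle\cdot\bigotimes_vt_v(\phi_{1,v})t_v(\phi_{2,v})
=\Lambda(\pi)\cdot\bigotimes_vZ^\natural_{\pi_v}(\phi_{1,v},\phi_{2,v}).
\end{equation}
For some $m$, the left side is not identically zero. Hence $Z^\natural_{\pi_v}$ is a nonzero multiple of $(\phi_1,\phi_2)\mapsto t_v(\phi_1)t_v(\phi_2)$ for every $v$, and the multiple is $1$ for almost all $v$.

It follows that every $\pi_v$ is $\theta$-fixed. After rescaling $B$ and finitely many $t_v$, we may assume that $t_v=t_{\pi_v}$ for all $v$. Now \eqref{E:key} says that $\langle B^2m,m\rangle=\Lambda(\pi)$ for all unit vectors $m$, so that
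\[ B^2=\Lambda(\pi)\cdot\mathrm{Id}. \]
Choose an orthonormal basis of $M_\pi$ consisting of eigenvectors of $B$. On each corresponding irreducible summand, $T_\phi$ acts as $\LL(\pi)\bigotimes_vt_{\pi_v}(\phi_v)$, where the eigenvalue $\LL(\pi)$ satisfies $\LL(\pi)^2=\Lambda(\pi)$. The trace on this summand is $\LL(\pi)\prod_vJ_{\pi_v}(\phi_v)$.

\vskip 5pt
\noindent{\bf \underline{Case 2: $T_\phi P_\pi=0$ for all $\phi$}.}
\vskip 5pt

Here $\pi$ contributes nothing to the trace. If some $\pi_v$ is not $\theta$-fixed, then $\pi$ does not occur in the asserted sum. If every $\pi_v$ is $\theta$-fixed, then every $Z^\natural_{\pi_v}$ is nonzero, and Theorem \ref{T:rallis} forces $\Lambda(\pi)=0$. We then put $\LL(\pi)=0$.

\vskip 5pt

Summing over $\pi$ gives the expansion. It converges absolutely because $T_\phi$ is of trace class. This proves Theorem \ref{T:main}.

\vskip 5pt

To deduce Corollary \ref{C:definite}, take $\phi=h_\lambda\otimes\phi_f$. The $h_\lambda$ are orthonormal, so by Proposition \ref{P:compact} only the $\pi$ with $\pi_\infty\cong\pi_\lambda$ contribute. Among these, only finitely many have vectors fixed by the stabilizer of $\phi_f$. The same proposition shows that
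\[ \LL_f(\pi)=\LL(\pi)\prod_{v|\infty}J_{\pi_v}(h_{\lambda_v}) \]
has the asserted square.

\section{\textbf{Proof of Theorem \ref{T:recip}}}

By Theorem \ref{T:main}, it suffices to show that the right side of the asserted identity equals $J(\phi)$. The group $G'=\GL_E(V)\cong\GL_n(E)$ acts on $\h^\times$ by $x\cdot g=g^*xg$. The stabilizer $U_x$ of $x$ is a unitary group, and $U_1=G$. For a cusp form $e$ on $G'(\A)$ and $x\in\h^\times(F)$, put
\[ \mathcal{P}_x(e)=\int_{[U_x]}e(h)\,dh, \]
using Tamagawa measures. We take $S$ to contain the archimedean places, the dyadic places, and all places at which any of our data is ramified.

\vskip 5pt

We shall use the following known results. Let $\Pi$ be a cuspidal representation of $G'(\A)/\RR_{>0}$. Let $e\in\Pi$ have Whittaker function $\prod_vW_v$, with $W_v$ the normalized spherical vector $W_v^0$ for almost all $v$. The constants $c,c'\neq0$ below are independent of $\Pi$ and $x$.

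\begin{enumerate}[(P1)]
\item The period $\mathcal{P}_x$ vanishes on $\Pi$ unless $\Pi$ is the base change of a cuspidal representation $\tau$ of $\GL_n(\A)$ (see \cite{flo}). In that case $\Pi$ has exactly two such descents, $\tau$ and $\tau\otimes\eta$ \cite{ac}.

\item For $x\in\h_v^\times$ there are functionals $\alpha_x^{\tau_v}$ on the Whittaker model of $\Pi_v$, depending only on $\tau_v$, with $\alpha^{\tau_v}_{x\cdot g}(W)=\alpha^{\tau_v}_x(\Pi_v(g)W)$. They are defined in \cite{flo} by an identity of Bessel distributions. We multiply them by the local factor of $L(1,\tau\times\tau^\vee\otimes\eta)$, so that $\alpha^{\tau_v}_x(W_v^0)=1$ for unramified data. Put $\alpha_x^\tau(e)=\prod_v\alpha_{x_v}^{\tau_v}(W_v)$ for $x\in\h^\times(\A)$. Then $\alpha_x^{\tau\otimes\eta}=\eta(\det x)\alpha_x^\tau$, and by \cite[Theorem 10.2]{flo},
\[ \mathcal{P}_x(e)=c\,L(1,\tau\times\tau^\vee\otimes\eta)\,\alpha_x^\tau(e)\qquad(x\in\h^\times(F)). \]

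\item For $v\notin S$, the characteristic function of $\h(\OO_v)$ matches that of $M_n(\OO_v)$ \cite{j}. We use the transfer factor of \cite{j}. Multiplying it by $\eta\circ\det$ would only exchange the labels $\tau$ and $\tau\otimes\eta$.

\item By \cite{js}, one has $\|e\|^2=c'\operatorname{Res}_{s=1}L(s,\Pi\times\Pi^\vee)\prod_v\|W_v\|^2$, for the usual local norms normalized by $L(1,\Pi_v\times\Pi_v^\vee)$.
\end{enumerate}

\vskip 5pt

Let $d^\times x$ be an invariant measure on $\h_v^\times$, giving volume $1$ to the unimodular elements when $v\notin S$. For $\varphi\in C_c^\infty(\h_v^\times)$, define
\begin{equation}\label{E:I}
I_{\tau_v}(\varphi)=\sum_W\Big(\int_{\h_v^\times}\varphi(x)|\det x|^{n/2}\alpha_x^{\tau_v}(W)\,d^\times x\Big)\,\overline{\alpha_1^{\tau_v}(W)},
\end{equation}
where $W$ runs over an orthonormal basis of the Whittaker model adapted to the $K$-types.

\vskip 5pt

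Matching is preserved when both functions are multiplied by the same function of the determinant. Apply the Bessel identity defining $\alpha^{\tau_v}$ to the parts of the functions in (P3) on which $|\det|$ is constant. Only spherical vectors contribute, and the unramified Godement--Jacquet integral \cite{gj} gives
\begin{equation}\label{E:unram}
\int_{\h(\OO_v)}|\det x|^{s+n/2}\alpha_x^{\tau_v}(W_v^0)\,d^\times x=L(s+\tfrac12,\tau_v)\qquad(v\notin S),
\end{equation}
as power series in $q_v^{-s}$.

\vskip 5pt

Now consider the function on $[G']$ given by
\[ K_\phi(g)=|\det g|_E^{n/2}\sum_{x\in\h^\times(F)}\phi(g^*xg). \]
Since $\phi_u$ is supported on invertible elements, we have $J(\phi)=\int_{[G]}K_\phi(g)\,dg$.

\begin{lemma}
The function $K_\phi$ is cuspidal, and it is rapidly decreasing on $[G']$ together with all its derivatives.
\end{lemma}

\begin{proof}
The group $G'(F_u)$ acts on $\h_u\cong M_n(F_u)$ by left and right multiplication, and $\phi_u$ is a cusp form. This gives cuspidality.

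The term $x=0$ is absent from the sum. Hence, for every $N$, we have $K_\phi(ag)\ll a^{-N}\|g\|^{C(N)}$ for $a\geq1$ in the central subgroup $\RR_{>0}$ and $|\det g|_E=1$. The same bound holds for all derivatives, with the same $C(N)$.

By Lemma \ref{L:cusp}, $\widehat\phi_u$ is again a cusp form supported on invertible elements. Poisson summation therefore gives $K_\phi(g)=K_{\widehat\phi}((g^*)^{-1})$, and so the analogous bounds hold for $a\leq1$. Cuspidality turns uniform moderate growth in $g$ into rapid decay.
\end{proof}

For a cusp form $e$, the integral
\[ z(s,e)=\int_{[G']}K_\phi(g)\,e(g)\,|\det g|_E^s\,dg \]
is thus entire. Expand $K_\phi$ in the cuspidal spectrum, and integrate over the compact set $[G]$. Up to a constant depending only on the measures, we get
\begin{equation}\label{E:expand}
J(\phi)=\sum_\Pi\int_\RR\sum_e z(it,e)\,\overline{\mathcal{P}_1(e)}\,dt.
\end{equation}
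Here $\Pi$ is unramified outside $S$ and supercuspidal above $u$, and $e$ runs over an orthonormal basis of factorizable vectors of $\Pi$ which are spherical outside $S$.

By (P1), we may assume that $\Pi$ is the base change of some $\tau$. Then $\tau$ is unramified outside $S$ and supercuspidal at $u$. Conversely, every such $\tau$ has cuspidal base change, since $u$ splits in $E$.

\vskip 5pt

For $\operatorname{Re}s\gg0$, unfolding gives
\[ z(s,e)=\sum_{x\in\h^\times(F)/G'(F)}\int_{U_x(\A)\backslash G'(\A)}\phi(x\cdot g)\,|\det g|_E^{s+n/2}\,\mathcal{P}_x(\Pi(g)e)\,dg. \]
By the classification of Hermitian forms, distinct rational orbits lie in distinct adelic orbits. The union of these adelic orbits is $\{x\in\h^\times(\A):\eta(\det x)=1\}$. Using (P2), we see that $z(s,e)$ is a fixed nonzero multiple of
\[ L(1,\tau\times\tau^\vee\otimes\eta)\int_{\h^\times(\A)}\phi(x)|\det x|^{s+n/2}\big(\alpha_x^\tau(e)+\alpha_x^{\tau\otimes\eta}(e)\big)\,d^\times x. \]

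Group the $x$ according to the ideal generated by $\det x$ outside $S$. Each part is an integral over a compact set, and it factors over the places. By \eqref{E:unram}, the integral above equals
\[ \sum_{\tau'\in\{\tau,\ \tau\otimes\eta\}}L^S(s+\tfrac12,\tau')\prod_{v\in S}\int_{\h_v^\times}\phi_v(x)|\det x|^{s+n/2}\alpha_x^{\tau'_v}(W_v)\,d^\times x. \]
This expression is entire, so the formula for $z(s,e)$ holds for all $s$.

\vskip 5pt

We substitute this into \eqref{E:expand}. In the term indexed by $\tau'$, we evaluate $\mathcal{P}_1(e)$ by applying (P2) to $\tau'$. We then use (P4) to pass to local orthonormal bases. The local sums become \eqref{E:I}. Since
\[ L(s,\Pi\times\Pi^\vee)=L(s,\tau\times\tau^\vee)\,L(s,\tau\times\tau^\vee\otimes\eta), \]
the remaining global factor is
\[ \frac{L(1,\tau\times\tau^\vee\otimes\eta)^2}{\operatorname{Res}_{s=1}L(s,\Pi\times\Pi^\vee)}
=\frac{L(1,\tau\times\tau^\vee\otimes\eta)}{\operatorname{Res}_{s=1}L(s,\tau\times\tau^\vee)}. \]
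This proves Theorem \ref{T:recip}.

\section{\textbf{Proof of Theorem \ref{T:density}}}

Since the $J_\pi$ are invariant, (ii) implies (i). Assume (i). By Theorem \ref{T:main}, we have $J(\phi)=0$ for every factorizable $\phi$ whose component at $u$ is $\phi_u$. By Harish-Chandra's density theorem \cite[Theorem 3.1]{hc}, it suffices to show that all regular semisimple orbital integrals of $\phi_u$ vanish.

Suppose that the orbital integral at $X_u$ is nonzero. Then it is nonzero on a neighbourhood of $X_u$. We shall construct a test function with $J(\phi)\neq0$.

\begin{enumerate}[$\bullet$]
\item The irreducible factors over $F_u$ of the characteristic polynomial of $X_u$ give an orthogonal decomposition of $V_u$. The orthogonal decompositions with given dimensions form an open subvariety of a flag variety over $E$, and the $G_u$-orbits on its $F_u$-points are open. By weak approximation, we may conjugate $X_u$ so that its decomposition comes from a decomposition $V=\bigoplus_iV_i$ over $E$.

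Choose $X_0=\bigoplus_iX_i\in\h(F)$ close to $X_u$. Then the orbital integral of $\phi_u$ at $X_0$ is nonzero. Moreover,
\[ D:=F[X_0]=\prod_iF_i, \]
where each $F_i$ is a field with exactly one place above $u$.

\vskip 5pt

\item Let $k$ be $F$ or a completion of $F$, and let $X\in\h(k)$ have the same characteristic polynomial $Q$ as $X_0$. Write $X=gX_0g^{-1}$ with $g\in G'(k)$. Then $g^*g$ is self-adjoint and commutes with $X_0$, so it lies in $(D\otimes k)^\times$. Let $\operatorname{inv}(X)$ be its class modulo norms from $D\otimes E\otimes k$. This class is trivial if and only if $X$ is $G(k)$-conjugate to $X_0$.

\vskip 5pt

\item For $v\neq u$, choose a compactly supported $\phi_v\geq0$ with $\phi_v(X_0)>0$, such that $\operatorname{inv}(X)$ is trivial for every $X$ in its support with characteristic polynomial $Q$. For almost all $v$ the function $\phi_v^0$ will do: there $g$ may be taken unimodular, and units are norms. At the remaining places, any function supported sufficiently near $X_0$ will do.

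The rational elements which contribute to $J(\phi)$ have their characteristic polynomials in the intersection of $F^n$ with a compact subset of $\A^n$. This intersection is finite. After shrinking the support at one place $v\neq u$, we may assume that only $Q$ occurs.

\vskip 5pt

\item Let $X\in\h(F)$ contribute to $J(\phi)$, and write $\operatorname{inv}(X)=(a_i)$. Each $a_i\in F_i^\times$ is a local norm from $F_i\otimes E$ at all places not above $u$. There is only one place of $F_i$ above $u$, so by the reciprocity law $a_i$ is a norm there as well. Hence $X$ is $G_u$-conjugate to $X_0$.
\end{enumerate}

\vskip 5pt

By \eqref{E:geom}, $J(\phi)$ is now a positive multiple of the orbital integral of $\phi_u$ at $X_0$. This is nonzero, a contradiction. Theorem \ref{T:density} follows.

\section{\textbf{Proof of Proposition \ref{P:diag}}}

The element $(g,g)$ preserves the Lagrangians $\h$ and $\delta\h$, and it acts on $\h$ with determinant $1$. Hence
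\[ \omega(g,g)\phi(X)=c(g)\,\phi(g^{-1}Xg) \]
for a continuous character $c=\prod_vc_v$ of $G(\A)$. Since $\Theta$ is invariant under $G(F)\times G(F)$ and under conjugation by $G(F)$, the character $c$ is trivial on $G(F)$. We must show that $c=1$.

\begin{enumerate}[$\bullet$]
\item Let $v$ be a finite place split in $E$, and put $M=M_n(F_v)$. We may identify $G_v$ with $\GL_n(F_v)$ and $\WW_v$ with $M\oplus M$, in such a way that
\[ (x,y)^*=(y,x),\qquad (g,h)(x,y)=(gxh^{-1},hyg^{-1}). \]
The two summands are Lagrangian, and they are paired by a multiple of $\tr(xy)$. In the corresponding Schr\"odinger model $\Sw(M)$, we have
\[ \omega(g,1)\varphi(x)=\xi(g)\,|\det g|^{-n/2}\,\varphi(g^{-1}x) \]
for a unitary character $\xi$.

\vskip 5pt

\item The antilinear operator $C$ implements the exchange of the two summands. By Schur's lemma for the Heisenberg group, it is given in this model, up to a scalar, by complex conjugation followed by the Fourier transform for a multiple of $\tr(xy)$. This Fourier transform takes $|\det h|^{-n/2}\varphi(h^{-1}x)$ to $|\det h|^{n/2}\widehat\varphi(xh)$. Therefore
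\begin{equation}\label{E:split}
\omega(g,h)\varphi(x)=\xi(g)\overline{\xi(h)}\,\Big|\frac{\det h}{\det g}\Big|^{n/2}\varphi(g^{-1}xh).
\end{equation}
In particular, $\omega(g,g)\varphi(x)=\varphi(g^{-1}xg)$.

\vskip 5pt

\item Up to a scalar, there is a unique functional on $\omega_v$ which is invariant under $\rho(\delta\h_v)$. On $\Sw(\h_v)$ it is $\phi\mapsto\phi(0)$, so $\omega(g,g)$ multiplies it by $c_v(g)$.

On the other hand, $\delta\h_v=\{(x,-x)\}$. So on $\Sw(M)$ the functional is
\[ \varphi\longmapsto\int_M\varphi(x)\,\psi_v(\beta\tr x^2)\,dx \]
for some $\beta\in F_v^\times$. This is invariant under conjugation. Hence $c_v=1$.

\vskip 5pt

\item Thus $c$ is trivial on $G(F)$ and on $G_v$ for every split finite $v$. By strong approximation, it is trivial on $\mathrm{SU}(V)(\A)$. So $c=c_0\circ\det$ for an automorphic character $c_0$ of $\U_1$.

The Hecke character $z\mapsto c_0(z/\bar z)$ of $E$ is trivial at all primes of $E$ which are split over $F$. These primes have density one, so the character is trivial. By Hilbert's Theorem 90, we conclude that $c_0=1$.
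\end{enumerate}

\vskip 5pt

This proves Proposition \ref{P:diag}.

\end{document}
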